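\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\comp}[1]{\overline{#1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EH}{Erd\H{o}s-Hajnal}

\title{Clique-Stable Set Separation in Perfect Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Clique-Stable Set separator} of a graph is a family of bipartitions $(B,W)$ of its vertices such that, whenever a clique $K$ and a stable set $S$ are disjoint, some member of the family satisfies $K\subseteq B$ and $S\subseteq W$. Yannakakis asked in 1991 whether perfect graphs have such separators of polynomial size. Lagoutte and Trunck gave a positive answer for perfect graphs with no balanced skew-partition. For the whole class, the best bound was $n^{\mathcal{O}(\log n)}$, which holds for arbitrary graphs and is now known to be tight for them.

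We answer Yannakakis' question: every perfect graph on $n\geq 2$ vertices has a Clique-Stable Set separator of size at most $n^{10}$. The proof is elementary and uses no decomposition theorem. It applies to a larger hereditary class, defined by excluding the cycle of length five, one family of wheels, and the complements of these wheels. We also deduce a polynomial bound for all Berge trigraphs.
\end{abstract}

\noindent\textbf{Keywords:} Clique-Stable Set separation, perfect graph, communication complexity, trigraph

\section{Introduction}

In his 1991 paper on extended formulations, Yannakakis \cite{Yannakakis} asked whether the Stable Set polytope of a perfect graph is the projection of a polytope with polynomially many facets. He isolated a purely combinatorial necessary condition. Say that a bipartition $(B,W)$ of the vertices, or \emph{cut}, \emph{separates} a clique $K$ and a stable set $S$ if $K\subseteq B$ and $S\subseteq W$. A \emph{Clique-Stable Set separator} (CS-separator) is a family of cuts in which every disjoint such pair is separated by some member. A small extended formulation yields a small CS-separator, which raises the following question: does every perfect graph have a CS-separator of polynomial size? Yannakakis proved that $n^{\mathcal{O}(\log n)}$ cuts suffice for every graph on $n$ vertices, and that polynomially many suffice for comparability graphs and chordal graphs.

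The case of arbitrary graphs is now understood, and the answers are negative. Fiorini et al.\ \cite{Fiorini} ruled out polynomial extended formulations, and G\"o\"os \cite{Goos} ruled out polynomial CS-separators. His lower bound was improved by Balodis et al.\ \cite{Balodis}, and recently by Pabbaraju \cite{Pabbaraju}, who showed that some graphs need $n^{\Omega(\log n)}$ cuts.

On the positive side, Bousquet, Lagoutte and Thomass\'e \cite{BLT} obtained polynomial CS-separators for the graphs that exclude a fixed split graph as an induced subgraph, and for hereditary classes with the Strong \EH\ property. By a theorem of Bonamy, Bousquet and Thomass\'e \cite{BBT}, the second result covers weakly chordal graphs. Further classes were treated by Bousquet, Lagoutte, Maffray and Pastor \cite{BLMP} and by Chudnovsky and Seymour \cite{CS}. Neither of the two criteria of \cite{BLT} applies to perfect graphs: every split graph is perfect, and Fox \cite{Fox} showed that the Strong \EH\ property already fails for comparability graphs.

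The work closest to ours is that of Lagoutte and Trunck \cite{LT}. They started from the decomposition theorem behind the Strong Perfect Graph Theorem \cite{SPGT,trigraphs}, handled the basic classes and the 2-joins, and obtained CS-separators of size $\mathcal{O}(n^2)$ for perfect graphs with no balanced skew-partition. Hu and Laurent \cite{HL} allowed skew-partitions in their study of extended formulations, with bounds that are polynomial when the decomposition tree has logarithmic depth. To our knowledge, no bound better than $n^{\mathcal{O}(\log n)}$ was known for the CS-separators of all perfect graphs.

We prove that \emph{every perfect graph on $n\geq 2$ vertices has a CS-separator of size at most $n^{10}$}. Thus the hypothesis on balanced skew-partitions in \cite{LT} can be dropped, at the price of a larger exponent. Table~\ref{tab:bounds} summarizes the situation. The only property of perfect graphs that we use is that they contain no odd hole and no odd antihole, and in fact a weaker assumption is enough.

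\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|}
\hline
Class & Size of a CS-separator & Reference\\ \hline\hline
All graphs & $n^{\Theta(\log n)}$ in the worst case & \cite{Yannakakis,Pabbaraju}\\ \hline
Comparability graphs, chordal graphs & polynomial & \cite{Yannakakis}\\ \hline
Weakly chordal graphs & polynomial & \cite{BLT,BBT}\\ \hline
Perfect, no balanced skew-partition & $\mathcal{O}(n^2)$ & \cite{LT}\\ \hline
All perfect graphs & at most $n^{10}$ & Corollary~\ref{cor:perfect}\\ \hline
\end{tabular}
\caption{Bounds on CS-separators for graphs on $n$ vertices.}
\label{tab:bounds}
\end{table}

It follows that on perfect graphs the disjointness of a clique and a stable set can be certified with $\mathcal{O}(\log n)$ bits of communication, whereas $\Omega(\log^2 n)$ bits are needed in general. It also follows that the rectangle covering bound cannot exclude polynomial extended formulations for perfect graphs. We do not settle whether such formulations exist, and our proof does not provide an efficient way to list the cuts.

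The proof does not decompose the graph. We first try to separate $K$ and $S$ by a cut built from the neighborhoods of ten vertices, in the spirit of \cite{BLT,CS}. When this fails, the pair extends to a structure that we call a \emph{tangle}, by a loose analogy with those of Robertson and Seymour \cite{RS}. A tangle comes with a cut that separates $K$ and $S$. We do not attempt to describe these cuts, and instead we count them. To do so, we remove the tangles one at a time and label each of them with a few vertices. This way of counting is borrowed from recursive teaching in learning theory \cite{Zilles}; labels of bounded size are also used in \cite{BLMP} to bound decomposition trees.

Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:tangles}, we reduce the problem to counting the cuts of tangles, and give a criterion for two tangles to have the same cut. In Section~\ref{sec:proof}, we construct the labels, prove the main theorem, and extend it to Berge trigraphs.

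\section{Definitions}
\label{sec:def}

We work in a self-complementary class $\G$ that contains all perfect graphs. It is defined by the two configurations that the proof needs to exclude: the cycle of length five, used in Section~\ref{sec:tangles}, and a kind of wheel, used in Section~\ref{sec:proof}.

\subsection{Graphs}

Graphs are finite and simple. The graph under study is denoted by $G$, its vertex set by $V$, its number of vertices by $n$, and its complement by $\comp{G}$. We write $N(v)$ for the set of neighbors of a vertex $v$, and $N[v]=N(v)\cup\{v\}$. For $Z\subseteq V$, we let $N[Z]=\bigcup_{z\in Z}N[z]$ and $N(Z)=N[Z]\setminus Z$. A set is \emph{connected} if it is non-empty and induces a connected subgraph. A vertex outside a set $X$ is \emph{complete} to $X$ if it is adjacent to all its vertices, and \emph{anticomplete} to $X$ if it is adjacent to none.

A set $T$ \emph{dominates} a set $X$ if every vertex of $X$ has a neighbor in $T$, and it \emph{antidominates} $X$ if it dominates $X$ in $\comp{G}$. We only use these terms for disjoint sets $T$ and $X$. Note that the empty set dominates $X$ exactly when $X$ is empty.

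Containment always refers to induced subgraphs. A \emph{hole} is an induced cycle of length at least four, and an \emph{antihole} is the complement of a hole. The hole of length five is denoted by $C_5$; it is isomorphic to its complement. A graph is \emph{Berge} if it contains no odd hole and no odd antihole. Perfect graphs are Berge, and we will not need the converse.

A \emph{gem-wheel} consists of a hole of length at least five and one more vertex, the \emph{center}, which has exactly four neighbors on the hole, these four being consecutive. Let $\G$ be the class of $C_5$-free graphs $G$ such that neither $G$ nor $\comp{G}$ contains a gem-wheel. Clearly $G\in\G$ if and only if $\comp{G}\in\G$.

\begin{obs}\label{obs:berge}
Every Berge graph belongs to $\G$.
\end{obs}

\begin{proof}
Consider a gem-wheel whose hole has length $\ell\geq 5$. Replacing the two middle neighbors of the center by the center itself gives a hole of length $\ell-1$. One of these two holes is odd, so a Berge graph contains no gem-wheel. It contains no $C_5$ either, and its complement is Berge.
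\end{proof}

The inclusion is strict, since $\G$ contains all holes and antiholes of length at least seven.

\subsection{Clique-Stable Set separation}

A \emph{cut} is an ordered pair $(B,W)$ with $B\subseteq V$ and $W=V\setminus B$; either side may be empty. Separation and CS-separators are defined as in the introduction, and the \emph{size} of a CS-separator is its number of cuts.

Let $X$ be a clique and $Y$ be a stable set disjoint from $X$. A \emph{crossing} of $(X,Y)$ is an induced path $y_1x_1x_2y_2$ with $x_1,x_2\in X$ and $y_1,y_2\in Y$. The next fact is a standard property of threshold graphs \cite{CH}, and we include its proof.

\begin{obs}\label{obs:threshold}
Let $X$ be a non-empty clique and $Y$ be a stable set disjoint from $X$. If $(X,Y)$ has no crossing, then some vertex of $X$ is anticomplete to $Y$, or some vertex of $Y$ is complete to $X$. This applies in particular if $G$ is $C_5$-free and some vertex $v$ satisfies $X\cap N[v]=\emptyset$ and $Y\subseteq N(v)$.
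\end{obs}

\begin{proof}
Choose $x_1\in X$ with as few neighbors in $Y$ as possible. If it has none, we are done, so let $y_1\in Y$ be a neighbor of $x_1$. Suppose that $y_1$ is not adjacent to some $x_2\in X$. By the choice of $x_1$, the vertex $x_2$ has a neighbor $y_2\in Y$ that is not adjacent to $x_1$, and $y_1x_1x_2y_2$ is a crossing. Hence $y_1$ is complete to $X$. For the last assertion, a crossing together with $v$ would induce a $C_5$.
\end{proof}

\section{Tangles in $C_5$-free graphs}
\label{sec:tangles}

A \emph{tangle} of $G$ is a quadruple $\tau=(K,S,B,W)$, where $(B,W)$ is a cut, $K\subseteq B$ is a clique and $S\subseteq W$ is a stable set, such that:
\begin{itemize}
\item[(T1)] no set of at most five vertices of $W$ dominates $K$;
\item[(T2)] no set of at most five vertices of $B$ antidominates $S$.
\end{itemize}
In particular, $K$ and $S$ are non-empty. We call $(B,W)$ \emph{the cut of $\tau$}. The definition is self-complementary: $(K,S,B,W)$ is a tangle of $G$ if and only if $(S,K,W,B)$ is a tangle of $\comp{G}$. From now on, the entries of a tangle named $\tau$ are $(K,S,B,W)$, and those of a tangle named $\tau'$ are $(K',S',B',W')$.

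\subsection{From pairs to tangles}

We first show that the pairs which do not extend to a tangle are easy to separate.

\begin{lemma}\label{lem:reduction}
Every $C_5$-free graph $G$ has a family $F_0$ of at most $2\sum_{i=0}^{5}\binom{n^2}{i}$ cuts with the following property. For every clique $K$ and every stable set $S$ disjoint from $K$, either some cut of $F_0$ separates $K$ and $S$, or $G$ has a tangle of the form $(K,S,B,W)$.
\end{lemma}

\begin{proof}
For $u,v\in V$, define
$$P(u,v)=N(u)\cap N[v]\qquad\text{and}\qquad Q(u,v)=N[u]\cup N(v).$$
Let $F_0$ consist of the cuts $(U,V\setminus U)$ where $U$ is a union of at most five sets $P(u,v)$, or an intersection of at most five sets $Q(u,v)$. This includes $U=\emptyset$ and $U=V$, so we may assume that $K$ and $S$ are non-empty.

Let $W$ be the set of vertices $w\notin K$ for which there exists $x_w\in K$ such that $w$ and $x_w$ have no common neighbor in $S$. Let $B=V\setminus W$. Then $K\subseteq B$ by definition, and $S\subseteq W$ because $S$ is stable. Since $K$ is a clique and $x_w\notin S$, every $w\in W$ satisfies
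\begin{equation}\label{eq:P}
K\cap N(w)\subseteq P(w,x_w)\qquad\text{and}\qquad S\cap P(w,x_w)=\emptyset .
\end{equation}

Next we claim that for every $b\in B$, there exists $y_b\in S$ such that
\begin{equation}\label{eq:Q}
K\subseteq Q(b,y_b)\qquad\text{and}\qquad S\cap Q(b,y_b)\subseteq N(b).
\end{equation}
The second inclusion holds for any $y_b\in S$, since $S$ is stable and $b\notin S$. For the first one, let $X=K\setminus N[b]$ and $Y=S\cap N(b)$. If $X$ is empty, any $y_b\in S$ will do. Otherwise $b\notin K$, and since $b\notin W$, every vertex of $K$ has a neighbor in $Y$. By Observation~\ref{obs:threshold}, some $y_b\in Y$ is complete to $X$, which proves the claim.

If a set $T\subseteq W$ of size at most five dominates $K$, then by \eqref{eq:P} the set $\bigcup_{w\in T}P(w,x_w)$ contains $K$ and is disjoint from $S$. If a set $T\subseteq B$ of size at most five antidominates $S$, then by \eqref{eq:Q} the same holds for $\bigcap_{b\in T}Q(b,y_b)$. In both cases a cut of $F_0$ separates $K$ and $S$. In the remaining case, $(K,S,B,W)$ is a tangle.
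\end{proof}

Since the cut of a tangle separates its clique from its stable set, it remains to bound the number of distinct cuts of tangles.

\subsection{Comparing two tangles}

The following two relations express that the cut of $\tau$ puts almost all of $K'$, or almost all of $S'$, on the correct side. Given two tangles $\tau$ and $\tau'$, we say that:
\begin{itemize}
\item $\tau$ \emph{captures the clique of} $\tau'$ if $K'\cap W$ is dominated by a set of at most three vertices of $W'$;
\item $\tau$ \emph{captures the stable set of} $\tau'$ if $S'\cap B$ is antidominated by a set of at most three vertices of $B'$.
\end{itemize}
Complementation exchanges the two relations. Our goal is to prove that if both occur between two tangles, in whichever directions, then the tangles have the same cut. We start with the case of opposite directions.

\begin{lemma}\label{lem:opposite}
Let $\tau$ and $\tau'$ be tangles of a $C_5$-free graph. If $\tau$ captures the clique of $\tau'$ and $\tau'$ captures the stable set of $\tau$, then $B=B'$.
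\end{lemma}

\begin{proof}
Let $T'\subseteq W'$ dominate $K'\cap W$ and let $T\subseteq B$ antidominate $S\cap B'$, with $|T|,|T'|\leq 3$. We first prove that $B\subseteq B'$. Suppose that there is a vertex $v\in B\cap W'$, and define
$$X=\{x\in K' : x \text{ is anticomplete to } T'\cup\{v\}\},\qquad
Y=\{y\in S : y \text{ is complete to } T\cup\{v\}\}.$$
The set $X$ is non-empty by (T1) for $\tau'$. The choice of $T'$ gives $X\subseteq B$, and the choice of $T$ gives $Y\subseteq W'$. Moreover $X\cap N[v]=\emptyset$ and $Y\subseteq N(v)$, so Observation~\ref{obs:threshold} applies.

If some $x\in X$ is anticomplete to $Y$, then $T\cup\{v,x\}$ is a subset of $B$ that antidominates $S$, contrary to (T2) for $\tau$. If some $y\in Y$ is complete to $X$, then $T'\cup\{v,y\}$ is a subset of $W'$ that dominates $K'$, contrary to (T1) for $\tau'$. Hence $B\subseteq B'$.

It follows that $K\cap W'$ and $S'\cap B$ are empty. So $\tau'$ captures the clique of $\tau$, and $\tau$ captures the stable set of $\tau'$. The same argument with $\tau$ and $\tau'$ exchanged now gives $B'\subseteq B$.
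\end{proof}

The next lemma will allow us to reduce the other case to this one.

\begin{lemma}\label{lem:one}
Let $\tau$ and $\tau'$ be tangles of a $C_5$-free graph. Then $\tau'$ captures the clique of $\tau$ or the stable set of $\tau$.
\end{lemma}

\begin{proof}
We first claim that for every $b\in B'$, there exists $s\in S'$ such that $K'\subseteq N[b]\cup N(s)$. This is clear if $K'\setminus N[b]$ is empty. Otherwise, no vertex $x\in K'\setminus N[b]$ is anticomplete to $S'\cap N(b)$, since $\{b,x\}$ would then antidominate $S'$. By Observation~\ref{obs:threshold}, some $s\in S'\cap N(b)$ is complete to $K'\setminus N[b]$, as claimed.

Now let $X=K\cap W'$ and $Y=S\cap B'$. If $X$ is empty, then $\tau'$ captures the clique of $\tau$, so assume that it is not. Suppose that $(X,Y)$ has a crossing $y_1x_1x_2y_2$. For $i=1,2$, the claim gives $s_i\in S'$ with $K'\subseteq N[y_i]\cup N(s_i)$. The vertices $x_1,x_2,s_1,s_2$ all belong to $W'$, so by (T1) some $z\in K'$ is anticomplete to them. Then $z\in N[y_1]\cap N[y_2]$. As $y_1$ and $y_2$ are distinct and non-adjacent, $z$ is a common neighbor of both. Thus $\{z,y_1,x_1,x_2,y_2\}$ induces a $C_5$, a contradiction.

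So $(X,Y)$ has no crossing. By Observation~\ref{obs:threshold}, either a vertex of $X\subseteq B$ antidominates $S\cap B'$, or a vertex of $Y\subseteq W$ dominates $K\cap W'$. In the first case $\tau'$ captures the stable set of $\tau$, and in the second case it captures its clique.
\end{proof}

\begin{lemma}\label{lem:same}
Consider two tangles of a $C_5$-free graph. If one of them captures the clique of the other, and one of them (possibly the same) captures the stable set of the other, then they have the same cut.
\end{lemma}

\begin{proof}
Name the tangles so that $\tau$ captures the clique of $\tau'$. If $\tau'$ captures the stable set of $\tau$, apply Lemma~\ref{lem:opposite}. Otherwise, $\tau$ captures the stable set of $\tau'$ by assumption, and $\tau'$ captures the clique of $\tau$ by Lemma~\ref{lem:one}. Then apply Lemma~\ref{lem:opposite} with $\tau$ and $\tau'$ exchanged.
\end{proof}

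\section{Proving the Clique-Stable Set separation}
\label{sec:proof}

\subsection{Labeling the tangles}

The goal of this subsection is to find, in any family of tangles, one that captures the cliques of all the members that agree with it on three suitably chosen vertices. Let us sketch the argument. We grow a connected set $C$ for as long as the clique of some tangle $\tau$ keeps a substantial part $X$ outside $N[C]$. When we have to stop, all the cliques of the family lie almost entirely in $N[C]$. On the other hand, the vertices of $N(C)$ have very restricted neighborhoods in $X$, because paths through $C$ would otherwise create a gem-wheel. This is what allows three vertices to control them. Taking a maximal connected set in this way is a classical device in the study of minimal separators (see for instance \cite{BB}).

There is one complication: $C$ may stop growing early, because all its neighbors lie in $B$. We then set $C$ aside and start a new connected set. The sets put aside in this way form the set $Z$ of Lemma~\ref{lem:extremal} below.

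Formally, given a tangle $\tau$ and a set $Z\subseteq V$, we say that:
\begin{itemize}
\item $\tau$ is \emph{far from} $Z$ if no set of at most one vertex of $W$ dominates $K\setminus N[Z]$; in particular $K\setminus N[Z]$ is then non-empty;
\item $Z$ is \emph{closed for} $\tau$ if $\tau$ is far from $Z$ and $N(Z)\subseteq B$;
\item $Z$ \emph{exhausts} $\tau$ if some set of at most two vertices of $W$ dominates $K\setminus N[Z]$.
\end{itemize}
If $Z$ exhausts $\tau$, then so does every superset of $Z$. If $\tau$ is not far from $Z$, then $Z$ exhausts $\tau$. Finally, since $K$ is disjoint from $W$,
\begin{equation}\label{eq:exhaust}
\text{if $w\in W$ and $\tau$ is not far from $Z\cup\{w\}$, then $Z$ exhausts $\tau$.}
\end{equation}

\begin{lemma}\label{lem:extremal}
Let $\T$ be a non-empty family of tangles of a graph $G$. There exist a tangle $\tau\in\T$ and two sets $Z,C\subseteq V$ such that:
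\begin{itemize}
\item[(i)] $C$ is empty or connected;
\item[(ii)] $\tau$ is far from $Z\cup C$, and $N(Z)\subseteq B$;
\item[(iii)] $Z\cup C$ exhausts every tangle of $\T$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a set \emph{good} if it is closed for at least one tangle of $\T$, and exhausts every tangle of $\T$ for which it is not closed. By (T1), the empty set is closed for every tangle, so it is good. Let $Z$ be a good set of maximum size, and let $\T_Z$ be the non-empty family of the tangles of $\T$ for which $Z$ is closed.

Consider the sets $C\subseteq V\setminus N[Z]$ that are empty or connected, and such that some tangle of $\T_Z$ is far from $Z\cup C$. The empty set is one of them. Choose such a set $C$ of maximum size, and a tangle $\tau\in\T_Z$ that is far from $Z\cup C$. Then (i) and (ii) hold. To obtain (iii), we prove the following.

\medskip
\noindent\textbf{Claim.} \emph{If $Z\cup C$ does not exhaust a tangle $\tau'\in\T$, then $C\neq\emptyset$ and $Z\cup C$ is closed for $\tau'$.}
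\medskip

Let $\tau'$ be such a tangle. Then $\tau'$ is far from $Z\cup C$. Moreover $Z$ does not exhaust $\tau'$, so $\tau'\in\T_Z$ because $Z$ is good. In particular $N(Z)\subseteq B'$. Assuming that the conclusion of the claim fails, we find a vertex $w\in W'\setminus(N[Z]\cup C)$ such that $C\cup\{w\}$ is connected.
\begin{itemize}
\item Suppose that $C=\emptyset$. Pick $x\in K'\setminus N[Z]$. By (T2), $x$ has a neighbor $w\in S'$. We have $w\notin Z$ because $x\notin N[Z]$, and $w\notin N(Z)$ because $w\in W'$.
\item Suppose that $C\neq\emptyset$ and $Z\cup C$ is not closed for $\tau'$. As $\tau'$ is far from $Z\cup C$, there exists $w\in N(Z\cup C)\cap W'$. We have $w\notin Z\cup C$, and $w\notin N(Z)$ because $w\in W'$. Hence $w$ has a neighbor in $C$.
\end{itemize}
In both cases, the maximality of $C$ shows that $\tau'$ is not far from $Z\cup C\cup\{w\}$. By \eqref{eq:exhaust}, $Z\cup C$ exhausts $\tau'$, a contradiction. This proves the claim.

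Now suppose that (iii) fails. By the claim, $C$ is non-empty and $Z\cup C$ is closed for at least one tangle of $\T$. By the claim again, $Z\cup C$ exhausts every tangle of $\T$ for which it is not closed. So $Z\cup C$ is a good set larger than $Z$, a contradiction.
\end{proof}

The next lemma is the only place where gem-wheels are used.

\begin{lemma}\label{lem:label}
Let $G$ be a graph containing no gem-wheel, and let $\T$ be a non-empty family of tangles of $G$. There exist $\tau\in\T$ and vertices $x_0,x_1\in K$ and $u\in W$ such that $\tau$ captures the clique of every $\tau'\in\T$ with $x_0,x_1\in K'$ and $u\in W'$.
\end{lemma}

\begin{proof}
Let $\tau$, $Z$ and $C$ be given by Lemma~\ref{lem:extremal}. Let $X=K\setminus N[Z\cup C]$, which is non-empty by (ii). Pick $x_0\in X$, and define
$$U=W\cap N[Z\cup C]\cap N(x_0).$$
A vertex of $U$ is not in $Z\cup C$, since $x_0$ has no neighbor there. It is not in $N(Z)$ either, since $N(Z)\subseteq B$. Therefore $U\subseteq N(C)$.

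Consider any $\tau'\in\T$ with $x_0\in K'$. As $K'$ is a clique and $x_0\notin W$, every vertex of $K'\cap W$ is adjacent to $x_0$. Thus
$$K'\cap W\ \subseteq\ \bigl(K'\setminus N[Z\cup C]\bigr)\ \cup\ \bigl(K'\cap U\bigr).$$
By (iii), the first set on the right-hand side is dominated by at most two vertices of $W'$. So it is enough to choose $x_1\in K$ and $u\in W$ in such a way that $u$ dominates $K'\cap U$ whenever $x_0,x_1\in K'$ and $u\in W'$.

If $U$ is empty, take $x_1=x_0$ and any $u\in W$. Otherwise, choose $u\in U$ with as many neighbors in $X$ as possible. Since $\tau$ is far from $Z\cup C$ and $u\in W$, some $x_1\in X$ is not adjacent to $u$.

Let $\tau'\in\T$ satisfy $x_0,x_1\in K'$ and $u\in W'$, and suppose that some $u'\in K'\cap U$ is not adjacent to $u$. We have $u'\neq u$ because $u'\in B'$ and $u\in W'$. We also have $u'\neq x_1$ because $u'\in W$ and $x_1\in B$, so $u'$ is adjacent to $x_1$ in the clique $K'$. By the choice of $u$, there is then a vertex $x_2\in X$ adjacent to $u$ and not to $u'$. The vertex $x_0$ is adjacent to both $u$ and $u'$, so $x_0,x_1,x_2$ are distinct, and they are pairwise adjacent since they belong to $K$. Hence $ux_2x_1u'$ is an induced path, and $x_0$ is complete to it.

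Both $u$ and $u'$ belong to $N(C)$, so $C$ is non-empty, and it is connected by (i). Let $R$ be a shortest path from $u$ to $u'$ in the subgraph induced by $C\cup\{u,u'\}$. It is an induced path of length at least two. Its interior lies in $C$, so it contains no neighbor of $x_0$, $x_1$ or $x_2$. Consequently $R$ and $ux_2x_1u'$ form a hole of length at least five, on which the neighbors of $x_0$ are exactly $u,x_2,x_1,u'$. This is a gem-wheel, a contradiction.
\end{proof}

\subsection{In perfect graphs}

We now combine Lemma~\ref{lem:label}, applied both in $G$ and in $\comp{G}$, with the criterion of Lemma~\ref{lem:same}.

\begin{lemma}\label{lem:count}
The tangles of a graph $G\in\G$ have at most $n^6$ distinct cuts.
\end{lemma}

\begin{proof}
For each cut that is the cut of a tangle, select one such tangle, and let $\T$ be the resulting family. As long as some tangles of $\T$ are unlabeled, apply Lemma~\ref{lem:label} to the family of unlabeled tangles, and give the tangle $\tau$ it provides the label $\lambda(\tau)=(x_0,x_1,u)$. This defines a map $\lambda:\T\to V^3$.

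Suppose that $\lambda(\tau)=\lambda(\tau')=(x_0,x_1,u)$, where $\tau$ was labeled before $\tau'$. Since this triple is the label of $\tau'$, we have $x_0,x_1\in K'$ and $u\in W'$. Since $\tau'$ was still unlabeled when $\tau$ was chosen, $\tau$ captures the clique of $\tau'$.

Run the same procedure in $\comp{G}$, on the tangles $(S,K,W,B)$ with $(K,S,B,W)\in\T$. This defines a second map $\comp{\lambda}:\T\to V^3$. If two distinct tangles have the same image under $\comp{\lambda}$, then one of them captures the stable set of the other.

By Lemma~\ref{lem:same}, two distinct tangles with the same image under both maps would have the same cut, which does not happen in $\T$. So the map $(\lambda,\comp{\lambda}):\T\to V^6$ is injective.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
Every graph of $\G$ on $n\geq 2$ vertices admits a CS-separator of size at most $n^{10}$.
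\end{theorem}

\begin{proof}
If $n=2$, take all four cuts. Otherwise, take the family $F_0$ of Lemma~\ref{lem:reduction} together with the cuts of all the tangles. By that lemma, this is a CS-separator. We use Lemma~\ref{lem:count} and the standard inequality $\sum_{i=0}^{5}\binom{m}{i}\leq (em/5)^5$, valid for $m\geq 5$. Since $(e/5)^5<1/20$, the size of the separator is at most
$$2\sum_{i=0}^{5}\binom{n^2}{i}+n^6\ \leq\ \frac{n^{10}}{10}+n^6\ \leq\ n^{10}.\qedhere$$
\end{proof}

Together with Observation~\ref{obs:berge}, this answers Yannakakis' question.

\begin{coro}\label{cor:perfect}
Every perfect graph on $n\geq 2$ vertices admits a CS-separator of size at most $n^{10}$.
\end{coro}

Let us justify the two consequences announced in the introduction. Suppose that one player holds a clique of a perfect graph and another holds a stable set. If the two sets are disjoint, the index of a separating cut is a certificate of $\lceil 10\log_2 n\rceil$ bits that each player checks alone. If they intersect, no such certificate exists.

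As for the Stable Set polytope of a perfect graph, it is described by the non-negativity and clique inequalities \cite{Chvatal}. The slack of a stable set $S$ in the inequality of a clique $K$ is $1-|K\cap S|$. A cut $(B,W)$ thus defines a rectangle of positive entries of the slack matrix, with rows $K\subseteq B$ and columns $S\subseteq W$. Adding one rectangle for each non-negativity inequality, we cover the support of the matrix with at most $n^{10}+n$ rectangles.

\subsection{In Berge trigraphs}

The theorem of Lagoutte and Trunck is proved in \cite{LT} for a class of Berge trigraphs with no balanced skew-partition. We finish by extending the polynomial bound to all Berge trigraphs.

In a \emph{trigraph} \cite{trigraphs}, each pair of distinct vertices is a \emph{strong edge}, a \emph{strong antiedge} or a \emph{switchable pair}. A \emph{realization} is a graph obtained by keeping the strong edges, omitting the strong antiedges, and deciding freely for each switchable pair. A trigraph is \emph{Berge} if all its realizations are. A \emph{clique} is a set of vertices containing no strong antiedge, and a \emph{stable set} is one containing no strong edge. CS-separators are defined as for graphs. The last step of the proof below, which intersects several cuts, is taken from \cite[Lemma 4.4]{LT}.

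\begin{theorem}\label{th:trigraph}
Every Berge trigraph on $n\geq 2$ vertices admits a CS-separator of size at most $n^{40}$.
\end{theorem}

\begin{proof}
Let $G$ be the realization in which every switchable pair is an edge. It is a Berge graph, so by Observation~\ref{obs:berge} and Theorem~\ref{th:main} it has a CS-separator $F$ of size at most $n^{10}$. We show that the cuts $(B_1\cap\dots\cap B_4,\ W_1\cup\dots\cup W_4)$, with $(B_i,W_i)\in F$ for each $i$, form a CS-separator of the trigraph.

Let $K$ be a clique and $S$ be a stable set of the trigraph, with $K\cap S=\emptyset$. Then $K$ is a clique of $G$. All the edges of the induced subgraph $G[S]$ are switchable pairs, so every cycle of $G[S]$, induced or not, is an induced cycle of some realization. Hence $G[S]$ has no odd cycle of length at least five.

It is classical that such a graph is 4-colorable: color each vertex by its depth modulo 4 in a depth-first search forest. Every edge joins a vertex to one of its ancestors, so an edge with both ends of the same color would close a cycle of length $4j+1$ for some $j\geq 1$. Thus $S$ is the union of four stable sets $S_1,\dots,S_4$ of $G$. Choosing $(B_i,W_i)\in F$ that separates $K$ and $S_i$ gives a cut of the required form that separates $K$ and $S$.
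\end{proof}

\end{document}
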